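\documentclass[12pt, letterpaper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,esint,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\begin{document}
\title{Monge solutions, uniqueness and the pressure in the least action problem for incompressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Brenier's relaxation of Arnold's least action principle on the flat torus. This is the transport problem with a continuum of marginals whose time discretization leads to the cyclic surplus $\sum_{i=1}^{m-1}x_i\cdot x_{i+1}+x_m\cdot x_1$. For arbitrary endpoint data, we prove that every minimizer is concentrated on a graph over position and velocity at almost any given time, and is the only minimizer on each proper subinterval. We then show that the pressure gradient is a function satisfying a weighted $L^2$ bound, and that almost every trajectory obeys Newton's law. Finally, we disprove Brenier's conjecture that the pressure is semi-concave: in every dimension $n\geq 2$ there is a minimizer of bounded speed whose pressure is continuous on no open set. This example also shows that the exponent $2$ in our bound is optimal.
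\end{abstract}

\section{Introduction}

In multi-marginal optimal transport one prescribes the laws of $m$ points of $\R^n$ and seeks the joint law which maximizes the mean of a surplus $b(x_1,\ldots,x_m)$. The basic questions are whether the solution is unique and whether it is of Monge form, that is, concentrated on a graph. Positive answers were given by Gangbo and \'{S}wi\c{e}ch \cite{GS} for $\sum_{i<j}x_i\cdot x_j$ and by Kim and Pass \cite{KP} under a general twist condition. Pass and Vargas-Jim\'enez \cite{PV2,PV3} went beyond that condition, in particular for surpluses attached to graphs. One of their two guiding examples is the cycle
\begin{equation}\label{cycle}
\sum_{i=1}^{m-1}x_i\cdot x_{i+1}+x_m\cdot x_1 .
\end{equation}
With sufficiently regular marginals, it yields a unique solution lying on a graph over $x_1$ when $m\leq4$, but need not do so when $m\geq5$ \cite{PV1}. This paper concerns the problem from which \eqref{cycle} is derived, in which there is one marginal for each instant of time.

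Let $\T^n=\R^n/\mathbb Z^n$, with Lebesgue measure $\mathcal L^n$, and let $\Omega=C([0,1];\T^n)$. Fix a probability measure $\gamma$ on $\T^n\times\T^n$ with both marginals equal to $\mathcal L^n$. Denote by $\mathcal P(\gamma)$ the set of Borel probability measures on $\Omega$ under which $(\omega(0),\omega(1))$ has law $\gamma$. Denote by $\Pi(\gamma)$ the set of those for which, in addition, $\omega(t)$ has law $\mathcal L^n$ for every $t$. The Kantorovich formulation, due to Brenier \cite{Br89}, is to minimize
\begin{equation}\label{KP}
\A(\eta)=\int_\Omega\int_0^1\tfrac12|\dot\omega(t)|^2\,dt\,d\eta(\omega)\tag{KP}
\end{equation}
over $\eta\in\Pi(\gamma)$. Paths which are not absolutely continuous have infinite action. The Monge formulation is Arnold's variational principle for the Euler equations \cite{Ar}: given a volume preserving map $T_1$, minimize
\begin{equation}\label{MP}
\int_{\T^n}\int_0^1\tfrac12|\partial_tT_t(x)|^2\,dt\,dx\tag{MP}
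\end{equation}
over paths $(T_t)$ of volume preserving maps from the identity to $T_1$. In its classical form, with diffeomorphisms of a three dimensional cube, this problem may have no solution \cite{Sh}. Solutions to \eqref{KP} always exist, but they may be non-unique and may split the mass which starts at a point \cite{Br89,BFS}. As with long cycles, one cannot expect a graph over a single variable.

For finite $m$ there is an easy substitute. The dual potentials $u_i$ of \eqref{cycle} are convex. If the marginals are absolutely continuous, then $Du_i(x_i)=x_{i-1}+x_{i+1}$ almost surely, so every solution is a graph over two consecutive variables. With time step $\tau$, the functions $\tau^{-2}(|x|^2-u_i(x))$ play the part of the \emph{pressure} $p$ of the fluid, and the recursion is a discrete form of Newton's law
\begin{equation}\label{newton}
\ddot\omega(t)=-Dp(t,\omega(t)).
\end{equation}
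Convexity of $u_i$ gives only $D^2p\leq 2\tau^{-2}I$, so nothing of this argument survives as $\tau\to0$.

The regularity of $p$ has therefore been a central question for \eqref{KP}. Brenier proved that the pressure exists as a distribution, with $Dp$ determined by $\gamma$ \cite{Br93}, and then that $Dp$ is a measure \cite{Br99}. The best unconditional result we know of is that of Ambrosio and Figalli \cite{AF1}, namely $p\in L^2_{loc}((0,1);BV(\T^n))$; see also \cite{Sa}. This is too weak to give a meaning to \eqref{newton}, which Figalli and Mandorino \cite{FM} derived under an additional Sobolev hypothesis on $p$. Brenier \cite{Br13} conjectured that $p$ is in fact semi-concave in space at interior times, as the discrete potentials are. In particular, its Hessian would be a measure.

We show that this conjecture is false, and that the structure known for finite $m$ holds all the same. For every $\gamma$ and every solution $\eta$ to \eqref{KP}, we prove the following.
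\begin{enumerate}[label=(\roman*)]
\item For almost every $t_0$, the measure $\eta$ is concentrated on a graph over $(\omega(t_0),\dot\omega(t_0))$ (Theorem \ref{thm:monge}).
\item Whenever $s<t$ and $[s,t]\neq[0,1]$, it is concentrated on a graph over $(\omega(s),\omega(t))$, and its restriction to $[s,t]$ is the unique minimizer for its own endpoints (Theorem \ref{thm:unique}).
\item The pressure lies in $L^2_{loc}((0,1);W^{1,1}(\T^n))$, and \eqref{newton} holds along $\eta$-almost every path. If the speeds are bounded, then $p\in L^2_{loc}((0,1);H^1(\T^n))$ (Theorem \ref{thm:pressure}).
\end{enumerate}
In the other direction, for every $n\geq2$ we construct a solution with bounded speeds and a time independent pressure which, on every open set, fails to be continuous and fails to belong to $W^{1,q}$ for any $q>2$ (Theorem \ref{thm:example}).

Several ingredients come from earlier work. Comparing a solution with its translates in space and time, by means of nearly optimal dual variables, is the method of \cite{Br99}. That paper also shows that $\dot\omega(t)$ is determined by $\omega(0)$ and $\omega(t)$. Penalizations of the incompressibility constraint appear in \cite{MM}, and the averaging of a Riccati equation goes back to Hopf \cite{Ho}. The passage from averaged Lipschitz bounds to uniqueness of trajectories is in the spirit of Crippa and De Lellis \cite{CDL}. Our counterexample uses the uniform measure on an energy level, which for a quadratic pressure occurs in Brenier's example in the disc \cite{Br89,BFS}.

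Section 2 collects the duality results we need and proves an estimate for pairs of paths. The Monge property is established in Section 3 and uniqueness in Section 4. Section 5 treats the pressure and Newton's law. Section 6 contains the counterexample and some questions left open.

\section{Definitions and preliminaries}

Throughout, $D$ is the gradient in space, $B_r\subset\R^n$ is the ball of radius $r$ about the origin, and $\fint$ denotes an average. We write $\E_\eta$ for integration with respect to $\eta$, and $\A^*$ for the infimum in \eqref{KP}.

\subsection{The dual problem}

The next result is due to Brenier \cite{Br89,Br93}; for this formulation see \cite[Section 6]{AF2}.

\begin{theorem}\label{thm:known}
The value $\A^*$ is finite and attained. There is a distribution $p$ on $(0,1)\times\T^n$ with the following properties.
\begin{enumerate}
\item Let $\nu\in\mathcal P(\gamma)$, and suppose that $\omega(t)$ has density $\rho(t,\cdot)$ under $\nu$, where $\rho-1\in C_c^\infty((0,1)\times\T^n)$ and $\|\rho-1\|_{C^1}\leq\frac12$. Then
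\begin{equation}\label{multiplier}
\langle p,\rho-1\rangle\leq\A(\nu)-\A^*.
\end{equation}
\item For every solution $\eta$ and every $W\in C_c^\infty((0,1)\times\T^n;\R^n)$,
\begin{equation}\label{momentum}
\langle Dp,W\rangle=\E_\eta\int_0^1\dot\omega(t)\cdot\frac{d}{dt}\big[W(t,\omega(t))\big]\,dt .
\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{momentum}, $p$ is unique up to a distribution depending on time alone. We normalize it to have zero mean in space, and call it the \emph{pressure}.

The changes of time $t\mapsto t+\lambda\chi(t)$, with $\chi\in C^\infty_c(0,1)$ and $\lambda$ small, preserve $\Pi(\gamma)$. Differentiating the action at $\lambda=0$ gives $\E_\eta\int\chi'|\dot\omega|^2dt=0$ for every solution $\eta$. This is the familiar conservation of energy:
\begin{equation}\label{energy}
\E_\eta|\dot\omega(t)|^2=2\A^*\qquad\text{for almost every }t.
\end{equation}

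\subsection{Smooth approximate potentials}

Recall that $\A$ is lower semi-continuous for narrow convergence and that its sublevel sets are tight. The following standard fact allows us to pass to the limit in quadratic expressions in the velocity.

\begin{lemma}\label{lem:strong}
Suppose that $\eta_j\to\eta$ narrowly and $\A(\eta_j)\to\A(\eta)<\infty$. Then there are random paths $\omega_j,\omega$ with laws $\eta_j,\eta$, on a common probability space with measure $\mathbb P$, such that $\omega_j\to\omega$ uniformly almost surely and $\dot\omega_j\to\dot\omega$ in $L^2(dt\otimes\mathbb P)$.
\end{lemma}

\begin{proof}
Skorokhod's theorem provides the almost sure convergence. For $\xi\in C_c^\infty(0,1)$, the variables $\int\xi\dot\omega_j\,dt$ are bounded in $L^2(\mathbb P)$ and converge almost surely to $\int\xi\dot\omega\,dt$. Hence the bounded sequence $\dot\omega_j$ converges weakly to $\dot\omega$ in $L^2(dt\otimes\mathbb P)$. The norms converge by assumption, so the convergence is strong.
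\end{proof}

For $N\in\mathbb N$ and $\nu\in\mathcal P(\gamma)$, set
$$
\hat\nu(t,k)=\E_\nu e^{-2\pi ik\cdot\omega(t)},\qquad F_N(\nu)=\frac N2\int_0^1\sum_{k\in\mathbb Z^n,\ 0<|k|\leq N}|\hat\nu(t,k)|^2\,dt .
$$
Since $F_N$ is narrowly continuous, $\A+F_N$ has a minimizer $\eta_N$ in $\mathcal P(\gamma)$. Define
$$
p_N(t,x)=-N\sum_{0<|k|\leq N}\hat\eta_N(t,k)e^{2\pi ik\cdot x},\qquad
L^N_{s,t}(\omega)=\int_s^t\Big(\tfrac12|\dot\omega|^2-p_N(\tau,\omega(\tau))\Big)d\tau .
$$
The function $p_N$ is real and has zero mean in space. Let $c_N(x,y)$ be the minimum of $L^N_{0,1}$ over paths from $x$ to $y$.

\begin{lemma}\label{lem:penal}
\begin{enumerate}
\item The function $p_N$ is smooth. For $\eta_N$-almost every $\omega$ we have $L^N_{0,1}(\omega)=c_N(\omega(0),\omega(1))$ and $\ddot\omega=-Dp_N(t,\omega)$. Each derivative of $\omega$ is bounded independently of $\omega$.
\item Both $\A(\eta_N)$ and $\int c_N\,d\gamma$ converge to $\A^*$, and every narrow limit point of $(\eta_N)$ solves \eqref{KP}.
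\item For every $t$,
$$
\E_{\eta_N}\big[\Delta p_N(t,\omega(t))\big]\geq0,\qquad \E_{\eta_N}\big[\dot\omega(t)\cdot D\partial_tp_N(t,\omega(t))\big]\leq0 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $\A+F_N$ along the segment from $\eta_N$ to any $\nu\in\mathcal P(\gamma)$ of finite action gives $\E_{\eta_N}L^N_{0,1}\leq\E_\nu L^N_{0,1}$. Take for $\nu$ the image of $\gamma$ under a Borel selection of minimizing paths. It follows that $\eta_N$ is concentrated on minimizing paths.

These paths solve the Euler--Lagrange equation. Their actions and accelerations are uniformly bounded, and hence so are their speeds. If they are uniformly bounded in $C^j$, then the coefficients of $p_N$ are $C^j$, and the paths are uniformly bounded in $C^{j+2}$. This proves part 1.

As $F_N$ vanishes on $\Pi(\gamma)$, we have $\A(\eta_N)+F_N(\eta_N)\leq\A^*$. So $(\eta_N)$ is tight, and any limit point $\eta$ satisfies $\hat\eta(\cdot,k)=0$ for all $k\neq0$. Thus $\eta\in\Pi(\gamma)$. By lower semi-continuity, $\eta$ is a solution, $\A(\eta_N)\to\A^*$ and $F_N(\eta_N)\to0$. Part 2 follows because
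$$
\int c_N\,d\gamma=\E_{\eta_N}L^N_{0,1}=\A(\eta_N)+2F_N(\eta_N).
$$
Finally, the two expectations in part 3 equal $4\pi^2N\sum|k|^2|\hat\eta_N(t,k)|^2$ and $-N\sum|\partial_t\hat\eta_N(t,k)|^2$ respectively.
\end{proof}

For $a\in\T^n$ and $0<t\leq1$, let $u_N^a(t,x)$ be the minimum of $L^N_{0,t}$ over paths from $a$ to $x$. We use three classical properties of this value function \cite{CS}. It is locally Lipschitz in $(a,t,x)$. At each point where it is differentiable in $(t,x)$,
\begin{equation}\label{HJ}
\partial_tu_N^a+\tfrac12|Du_N^a|^2+p_N=0 .
\end{equation}
For every path $\zeta$ and all $0<s<t\leq1$,
\begin{equation}\label{DPP}
u_N^a(t,\zeta(t))-u_N^a(s,\zeta(s))\leq L^N_{s,t}(\zeta).
\end{equation}

\subsection{A preliminary result connecting translations and velocities}

From now on $r$ ranges over the numbers $2^{-j}$ with $j\geq4$. For each $r$, use Lemma \ref{lem:penal} to choose $N=N(r)$ such that
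\begin{equation}\label{choice}
\A^*-\int c_N\,d\gamma\leq r^2 .
\end{equation}
Given $0<\delta<\frac12$, put $J=[\delta,1-\delta]$ and $\chi_\delta(t)=\min\{1,t/\delta,(1-t)/\delta\}$. For a path $\omega$ of finite action and $h\in\R^n$, define
\begin{align*}
\mathcal E_r(\omega,h)&=L^N_{0,1}(\omega+\chi_\delta h)-c_N(\omega(0),\omega(1))\ \geq0,\\
G_r(\omega)&=\frac1{r^2}\fint_{B_{4r}}\mathcal E_r(\omega,h)\,dh,\\
g_r(t,\omega)&=\frac1r\Big(\fint_{B_{4r}}\big|\dot\omega(t)-Du_N^{\omega(0)}(t,\omega(t)+h)\big|^2dh\Big)^{1/2}.
\end{align*}
Thus $G_r$ measures how far the translates of $\omega$ are from being minimizing. The function $g_r$ is defined wherever $\dot\omega(t)$ exists, and does not depend on $\delta$.

Part 3 of the next lemma is our replacement for a Lipschitz bound on $Dp$.

\begin{lemma}\label{lem:main}
\begin{enumerate}
\item For every path $\omega$ of finite action, $\int_Jg_r(t,\omega)^2dt\leq2G_r(\omega)$.
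\item If $\eta$ solves \eqref{KP}, then $\E_\eta G_r\leq1+16/\delta$.
\item Let $\omega,\tilde\omega$ be paths of finite action which are differentiable at $t_0\in J$, with the same position and velocity there. Set
$$
H_r=G_r(\omega)+G_r(\tilde\omega),\qquad k_r(t)=g_r(t,\omega)+g_r(t,\tilde\omega).
$$
If both paths are differentiable at $t\in J$ and $\operatorname{dist}(\omega(t),\tilde\omega(t))\leq r$, then
\begin{equation}\label{pair}
|\dot{\tilde\omega}(t)-\dot\omega(t)|\leq C_n\,r\,\big(H_r+k_r(t_0)+k_r(t)\big),
\end{equation}
where $C_n$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L^N$, $u=u_N^{\omega(0)}$ and $\zeta=\omega+\chi_\delta h$. By \eqref{DPP}, the function
$$
\beta(t)=L_{0,t}(\zeta)-u(t,\zeta(t))
$$
is non-decreasing on $(0,1]$. It is non-negative, and $\beta(1)=\mathcal E_r(\omega,h)$.

By the theorems of Rademacher and Fubini, for almost every $h$ the function $u$ is differentiable at $(t,\omega(t)+h)$ for almost every $t\in J$. For such $h$, equation \eqref{HJ} gives
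$$
\beta'(t)=\tfrac12|\dot\omega(t)-Du(t,\omega(t)+h)|^2\qquad\text{almost everywhere in }J.
$$
Integrating over $J$ and averaging over $h$ proves part 1.

If $\omega$ has law $\eta$, then $\zeta(t)$ has law $\mathcal L^n$ for every $t$. The term containing $p_N$ therefore has zero expectation, and
$$
\E_\eta\,\mathcal E_r(\omega,h)=\A^*+h\cdot\E_\eta\int_0^1\chi_\delta'\dot\omega\,dt+\frac{|h|^2}{\delta}-\int c_N\,d\gamma .
$$
The term linear in $h$ has zero average on $B_{4r}$. Part 2 now follows from \eqref{choice}.

For part 3, let $\tilde u=u_N^{\tilde\omega(0)}$ and $w=\tilde u-u$. Take $s<s'$ in $J$. The inequality $\beta(s')-\beta(s)\leq\mathcal E_r(\omega,h)$ reads
$$
L_{s,s'}(\omega+h)\leq u(s',\omega(s')+h)-u(s,\omega(s)+h)+\mathcal E_r(\omega,h).
$$
On the other hand, \eqref{DPP} bounds the left side from below by the corresponding increment of $\tilde u$. This gives the first of the following inequalities, and the second follows by exchanging the two paths:
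\begin{align*}
w(s',\omega(s')+h)-w(s,\omega(s)+h)&\leq\mathcal E_r(\omega,h),\\
w(s',\tilde\omega(s')+h)-w(s,\tilde\omega(s)+h)&\geq-\mathcal E_r(\tilde\omega,h).
\end{align*}
For $z\in\R^n$ with $|z|=2r$, define
$$
\Phi_z(s)=\fint_{B_r}\big[w(s,\tilde\omega(s)+z+h)-w(s,\omega(s)+h)\big]dh .
$$
Both $B_r$ and $z+B_r$ lie in $B_{4r}$, so the last two inequalities imply
\begin{equation}\label{almostmonotone}
\Phi_z(s')\geq\Phi_z(s)-4^nr^2H_r\qquad\text{for }s<s'\text{ in }J.
\end{equation}

Now let $t$ be as in the statement. Let $\ell$ be the shortest vector from $\omega(t)$ to $\tilde\omega(t)$, so that $|\ell|\leq r$, and let $v=\dot{\tilde\omega}(t)-\dot\omega(t)$. As $w(t,\cdot)$ is Lipschitz,
$$
\Phi_z(t)=\int_0^1\fint_{B_r}Dw\big(t,\omega(t)+\theta(\ell+z)+h\big)\cdot(\ell+z)\,dh\,d\theta .
$$
The balls over which we average here lie within distance $4r$ of both $\omega(t)$ and $\tilde\omega(t)$. On each of them, by the Cauchy--Schwarz inequality, the mean of $|Du-\dot\omega(t)|+|D\tilde u-\dot{\tilde\omega}(t)|$ is at most $2^nr\,k_r(t)$. Since $|\ell+z|\leq3r$, we obtain
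\begin{equation}\label{linear}
|\Phi_z(t)-v\cdot(\ell+z)|\leq3\cdot2^nr^2k_r(t).
\end{equation}
The same estimate at $t_0$, where the velocities agree, gives $|\Phi_z(t_0)|\leq3\cdot2^nr^2k_r(t_0)$.

We may assume that $v\neq0$. If $t>t_0$, choose $z=-2rv/|v|$. Then $v\cdot(\ell+z)\leq-r|v|$, and \eqref{almostmonotone} and \eqref{linear} yield
$$
r|v|\leq4^nr^2H_r+3\cdot2^nr^2\big(k_r(t_0)+k_r(t)\big).
$$
If $t<t_0$, choose $z=2rv/|v|$. Then $v\cdot(\ell+z)\geq r|v|$, and the same bound follows. This is \eqref{pair}.
\end{proof}

\section{Monge solutions over position and velocity}

In this section we show that the trajectories of a solution do not branch, without using any regularity of the pressure.

\subsection{Monge solutions}

\begin{definition}
Let $\eta$ solve \eqref{KP}. A time $t_0\in(0,1)$ is \emph{regular} for $\eta$ if $\eta$-almost every path is differentiable at $t_0$ and $\liminf_{r\to0}\E_\eta\, g_r(t_0,\omega)^2<\infty$.
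\end{definition}

Almost every time is regular. Indeed, the first condition holds almost everywhere by Fubini's theorem. For the second, parts 1 and 2 of Lemma \ref{lem:main} and Fatou's lemma show that the lower limit is integrable on $[\delta,1-\delta]$ for every $\delta$.

\begin{proposition}\label{prop:nobranch}
Let $\eta$ solve \eqref{KP} and let $t_0$ be regular for $\eta$. Let $\omega,\tilde\omega$ be random paths on a common probability space, each with law at most $2\eta$. If $\omega(t_0)=\tilde\omega(t_0)$ and $\dot\omega(t_0)=\dot{\tilde\omega}(t_0)$ almost surely, then $\omega=\tilde\omega$ almost surely.
\end{proposition}

\begin{proof}
Fix $\delta$ such that $t_0\in J$, and use the notation of Lemma \ref{lem:main}. By part 2 of that lemma and the regularity of $t_0$,
$$
\liminf_{r\to0}\E\big[H_r+k_r(t_0)^2\big]<\infty .
$$
By Fatou's lemma, for almost every pair $(\omega,\tilde\omega)$ there are a number $M$ and a sequence of radii $r\to0$ along which $H_r+k_r(t_0)\leq M$. Fix such a pair and such a sequence. Part 1 of the lemma gives $\int_Jk_r^2\,dt\leq4M$.

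Suppose that the paths differ at some time of $J$ after $t_0$, and let $t^*\geq t_0$ be the infimum of these times. Then $\omega(t^*)=\tilde\omega(t^*)$. For small $r$, let $t_r$ be the first time after $t^*$ at which the distance between the paths equals $r$. Then $t_r\in J$, and $t_r\to t^*$ as $r\to0$. Integrating \eqref{pair} over $[t^*,t_r]$, we find
$$
r\leq\int_{t^*}^{t_r}|\dot{\tilde\omega}-\dot\omega|\,dt\leq C_n\,r\Big(M(t_r-t^*)+2\sqrt{M(t_r-t^*)}\Big).
$$
This is impossible for small $r$. Times before $t_0$ are treated in the same way.

Hence $\omega=\tilde\omega$ on $J$ almost surely. Letting $\delta\to0$ along a sequence completes the proof.
\end{proof}

Our first main result follows at once.

\begin{theorem}\label{thm:monge}
Let $\eta$ be any solution to \eqref{KP}. For almost every $t_0\in(0,1)$ there is a Borel map $T:\T^n\times\R^n\to\Omega$ such that
$$
\omega=T(\omega(t_0),\dot\omega(t_0))\qquad\text{for $\eta$-almost every }\omega.
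$$
\end{theorem}

\begin{proof}
Let $t_0$ be regular. Disintegrate $\eta$ with respect to $(\omega(t_0),\dot\omega(t_0))$, and let $\omega,\tilde\omega$ be conditionally independent samples. They coincide almost surely by Proposition \ref{prop:nobranch}. Therefore almost every conditional measure is a Dirac mass.
\end{proof}

\subsection{An example}

The velocity cannot be omitted from Theorem \ref{thm:monge}.

\begin{example}\label{ex:shift}
Let $\mathbf e_1,\ldots,\mathbf e_n$ be the standard basis, and let $\gamma$ be the law of $(x,x+\frac12\mathbf e_1)$ with $x$ uniform. Let $\eta_\pm$ be the law of $t\mapsto x\pm\frac t2\mathbf e_1$. All of these paths are shortest geodesics, so $\eta_+$, $\eta_-$ and their average solve \eqref{KP}. The average is not concentrated on a graph over $\omega(t)$ for any $t$, nor on a graph over $(\omega(0),\omega(1))$.
\end{example}

\section{Uniqueness}

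Example \ref{ex:shift} also shows that uniqueness can fail on the whole interval $[0,1]$. As for geodesics on a Riemannian manifold, it is restored as soon as the interval is shortened.

\begin{theorem}\label{thm:unique}
Let $\eta$ solve \eqref{KP}, and let $0\leq s<t\leq1$ with $[s,t]\neq[0,1]$. Let $\gamma_{s,t}$ be the law of $(\omega(s),\omega(t))$ under $\eta$.
\begin{enumerate}
\item The restriction of $\eta$ to $[s,t]$ is the unique solution to the problem \eqref{KP} posed on $[s,t]$ with endpoint law $\gamma_{s,t}$.
\item The measure $\eta$ is concentrated on the graph of a Borel map over $(\omega(s),\omega(t))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\sigma$ be any solution to the problem on $[s,t]$. Take $\omega$ with law $\eta$ and $\zeta$ with law $\sigma$, having the same positions at $s$ and $t$ and conditionally independent given these positions. Let $\tilde\omega$ equal $\zeta$ on $[s,t]$ and $\omega$ elsewhere.

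The law $\tilde\eta$ of $\tilde\omega$ belongs to $\Pi(\gamma)$, and $\A(\tilde\eta)\leq\A(\eta)$. So $\bar\eta=\frac12(\eta+\tilde\eta)$ solves \eqref{KP}. Choose a time $t_0\notin[s,t]$ which is regular for $\bar\eta$. The paths $\omega$ and $\tilde\omega$ agree near $t_0$, so Proposition \ref{prop:nobranch} shows that they agree everywhere. Thus $\zeta=\omega|_{[s,t]}$ almost surely, which proves part 1.

Since $\zeta$ and $\omega|_{[s,t]}$ are conditionally independent and equal, the latter is a function of $(\omega(s),\omega(t))$. Two samples of $\eta$ which are conditionally independent given these two positions therefore agree on $[s,t]$. Applying Proposition \ref{prop:nobranch} at a regular time in $(s,t)$, we see that they agree on $[0,1]$. This proves part 2.
\end{proof}

\begin{corollary}
Let $s,t$ be as above. Two solutions to \eqref{KP} which give the same law to $(\omega(s),\omega(t))$ are equal.
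\end{corollary}

\begin{proof}
Their average is a solution, so both are concentrated on one graph over $(\omega(s),\omega(t))$.
\end{proof}

\section{Regularity of the pressure and Newton's law}

For a solution $\eta$, let
$$
\kappa(t,x)=\E_\eta\big[\,|\dot\omega(t)|^2\ \big|\ \omega(t)=x\,\big]
$$
be the mean square speed at $(t,x)$. By \eqref{energy}, $\int\kappa(t,x)\,dx=2\A^*$ for almost every $t$.

\begin{theorem}\label{thm:pressure}
Let $\eta$ be any solution to \eqref{KP} and let $p$ be the pressure.
\begin{enumerate}
\item The pressure belongs to $L^2_{loc}((0,1);W^{1,1}(\T^n))$.
\item For $\eta$-almost every $\omega$, the velocity is locally absolutely continuous on $(0,1)$, and \eqref{newton} holds for almost every $t$.
\item For every $\chi\in C_c^\infty(0,1)$,
\begin{equation}\label{weighted}
\int_0^1\int_{\T^n}\chi(t)^2\,\frac{|Dp(t,x)|^2}{1+\kappa(t,x)}\,dx\,dt\leq(n+2\A^*)\int_0^1\chi'(t)^2dt .
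\end{equation}
\end{enumerate}
In particular, $p\in L^2_{loc}((0,1);H^1(\T^n))$ whenever $\kappa$ is bounded.
\end{theorem}

\begin{proof}
Fix $\chi\in C_c^\infty(0,1)$, and an interval $[a,b]\subset(0,1)$ whose interior contains the support of $\chi$. By Theorem \ref{thm:unique}, the restriction of $\eta$ to $[a,b]$ is the only solution for its endpoints. Apply the construction of Subsection 2.2 to this restricted problem, and let $\eta_N,p_N$ denote the resulting objects on $[a,b]$. By Lemma \ref{lem:penal}, $\eta_N$ converges to the restriction of $\eta$, and the actions converge.

\medskip\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{accN}
\E_{\eta_N}\int\chi^2\frac{|\ddot\omega|^2}{1+|\dot\omega|^2}\,dt\leq\E_{\eta_N}\int(\chi')^2\big(n+|\dot\omega|^2\big)dt .
\end{equation}
Let $\omega$ be a minimizing path for $p_N$, and put $P(t)=D^2p_N(t,\omega(t))$. Let $Y$ be the matrix solution of $\ddot Y=-PY$ with $Y(a)=0$ and $\dot Y(a)=I$. By Jacobi's necessary condition, $Y$ is invertible on $(a,b)$. The matrix $S=\dot YY^{-1}$ is symmetric and satisfies $\dot S+S^2+P=0$. Integrating the derivative of $\xi\cdot S\xi$, we get
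\begin{equation}\label{index}
Q(\xi):=\int\big(|\dot\xi|^2-\xi\cdot P\xi\big)dt=\int|\dot\xi-S\xi|^2dt
\end{equation}
for every smooth $\xi$ with compact support in $(a,b)$.

Set $B=\chi'I-\chi S$, and write $|B|$ for its Hilbert--Schmidt norm. Taking $\xi=\chi\mathbf e_i$ in \eqref{index} and summing over $i$ gives
\begin{equation}\label{space}
\int|B|^2dt=\int\big(n(\chi')^2-\chi^2\Delta p_N(t,\omega)\big)dt .
\end{equation}
Next take $\xi=\chi\dot\omega$. Differentiating the Euler--Lagrange equation gives $-P\dot\omega=\dddot\omega+D\partial_tp_N(t,\omega)$. Hence
$$
|\dot\xi|^2-\xi\cdot P\xi=(\chi')^2|\dot\omega|^2+\chi^2\dot\omega\cdot D\partial_tp_N(t,\omega)+\frac d{dt}\big(\chi^2\dot\omega\cdot\ddot\omega\big),
$$
and \eqref{index} becomes
\begin{equation}\label{time}
\int|\chi\ddot\omega+B\dot\omega|^2dt=\int\big((\chi')^2|\dot\omega|^2+\chi^2\dot\omega\cdot D\partial_tp_N(t,\omega)\big)dt .
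\end{equation}
By the triangle and Cauchy--Schwarz inequalities,
$$
\chi^2|\ddot\omega|^2\leq\big(|\chi\ddot\omega+B\dot\omega|^2+|B|^2\big)\big(1+|\dot\omega|^2\big).
$$
Add \eqref{space} and \eqref{time} and take expectations. The terms containing $p_N$ contribute non-positively, by part 3 of Lemma \ref{lem:penal}. This proves \eqref{accN}.

\medskip\noindent\textbf{Step 2.} We pass to the limit. Realize $\eta_N$ and the restriction of $\eta$ as in Lemma \ref{lem:strong}. By \eqref{accN}, the functions
$$
Z_N=\frac{\chi\ddot\omega_N}{(1+|\dot\omega_N|^2)^{1/2}}
$$
are bounded in $L^2(dt\otimes\mathbb P)$. Along a subsequence they converge weakly to some $Z$. As $(1+|\dot\omega_N|^2)^{1/2}$ converges strongly in $L^2$, it follows that
$$
\chi\ddot\omega_N\rightharpoonup Z(1+|\dot\omega|^2)^{1/2}\qquad\text{weakly in }L^1(dt\otimes\mathbb P).
$$
Test this against the product of a bounded random variable and a smooth function of time, and integrate by parts in time. We find that, almost surely, $\chi\ddot\omega=Z(1+|\dot\omega|^2)^{1/2}$ in the sense of distributions.

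Since $\chi$ is arbitrary, $\dot\omega$ is almost surely locally absolutely continuous, and $\E_\eta\int_K|\ddot\omega|\,dt<\infty$ for every compact $K\subset(0,1)$. Weak lower semi-continuity of the norm, \eqref{accN} and \eqref{energy} give
\begin{equation}\label{acc}
\E_\eta\int\chi^2\frac{|\ddot\omega|^2}{1+|\dot\omega|^2}\,dt\leq(n+2\A^*)\int(\chi')^2dt .
\end{equation}
We may now integrate by parts in \eqref{momentum}. Since $\omega(t)$ has law $\mathcal L^n$, this shows that $Dp$ is the locally integrable function $-\E_\eta[\ddot\omega(t)\mid\omega(t)=x]$. By Poincar\'e's inequality, $p\in L^1_{loc}((0,1);W^{1,1}(\T^n))$.

\medskip\noindent\textbf{Step 3.} We prove \eqref{newton}. First we extend \eqref{multiplier} to every $\nu\in\mathcal P(\gamma)$ of finite action whose density $\rho$ is bounded and equals $1$ for $t$ outside a compact interval $K\subset(0,1)$.

Choose $\phi\in C_c^\infty(0,1)$ equal to $1$ near $K$. Let $\omega$ have law $\nu$, and let $(\tau,X)\in\R\times\R^n$ be independent of $\omega$, with a smooth, even, compactly supported density. Let $\nu_\varepsilon$ be the law of
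$$
t\mapsto\omega\big(t+\varepsilon\tau\phi(t)\big)+\varepsilon\phi(t)X .
$$
For small $\varepsilon$ we have $\nu_\varepsilon\in\mathcal P(\gamma)$, and its density $\rho_\varepsilon$ is such that $\rho_\varepsilon-1$ is a space-time mollification of $\rho-1$. Moreover $\A(\nu_\varepsilon)\to\A(\nu)$. Apply \eqref{multiplier} to $(1-\theta)\eta+\theta\nu_\varepsilon$ with $\theta>0$ small, and divide by $\theta$. Letting $\varepsilon\to0$ gives \eqref{multiplier} for $\nu$, because $p$ is locally integrable.

Now let $U\subset\Omega$ be Borel, $\xi\in C_c^\infty((0,1);\R^n)$ and $\lambda\in\R$. Let $\nu$ be obtained from $\eta$ by replacing each $\omega\in U$ with $\omega+\lambda\xi$. Its density is at most $2$, so
$$
\int_U\int\big[p(t,\omega+\lambda\xi)-p(t,\omega)\big]dt\,d\eta\leq\int_U\int\Big(\lambda\dot\xi\cdot\dot\omega+\frac{\lambda^2}2|\dot\xi|^2\Big)dt\,d\eta .
$$
By Step 2, the quotients $\lambda^{-1}[p(t,x+\lambda\xi(t))-p(t,x)]$ converge to $Dp\cdot\xi$ in $L^1(dt\,dx)$. Dividing by $\lambda$ and letting $\lambda\to0$ from both sides, we obtain
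$$
\int_U\int\big(Dp(t,\omega)\cdot\xi-\dot\xi\cdot\dot\omega\big)dt\,d\eta=0 .
$$
As $U$ is arbitrary, and $\xi$ may be taken in a countable family which is dense for the $C^1$ norm on each compact subinterval, part 2 follows.

\medskip\noindent\textbf{Step 4.} Substitute \eqref{newton} into \eqref{acc}. By Jensen's inequality, the conditional mean of $(1+|\dot\omega(t)|^2)^{-1}$ given $\omega(t)=x$ is at least $(1+\kappa(t,x))^{-1}$. This proves \eqref{weighted}. Finally,
$$
\Big(\int|Dp(t,x)|\,dx\Big)^2\leq(1+2\A^*)\int\frac{|Dp(t,x)|^2}{1+\kappa(t,x)}\,dx
$$
for almost every $t$, which gives part 1.
\end{proof}

\begin{corollary}
For every solution $\eta$, the law $f_t$ of $(\omega(t),\dot\omega(t))$ has spatial marginal $\mathcal L^n$ and is a distributional solution of the kinetic Euler equation
$$
\partial_tf+v\cdot D_xf-Dp\cdot D_vf=0\qquad\text{in }(0,1)\times\T^n\times\R^n .
$$
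\end{corollary}

\begin{proof}
Differentiate a test function along $(t,\omega(t),\dot\omega(t))$, use \eqref{newton}, and integrate with respect to $dt\,d\eta$.
\end{proof}

\section{Discussion and negative examples}

The theorems above recover for \eqref{KP} the structure which convexity of the potentials provides for \eqref{cycle}. We now show that no form of this convexity remains. The reason is that, in two dimensions, the uniform measure on a sufficiently high energy level has constant spatial density whatever the potential may be. A one-sided bound on a Laplacian then suffices to make its trajectories minimizing.

\begin{proposition}\label{prop:flexible}
Let $\varphi\in L^\infty(\T^2)$ satisfy $-1\leq\varphi\leq0$, and $\Delta\varphi\geq-1$ in the sense of distributions. Then there are an endpoint law $\gamma$ and a solution to \eqref{KP} on $\T^2$, concentrated on paths of speed at most $\frac16$, whose pressure equals $-\frac1{72}e^{2\varphi(x)}$ up to an additive constant.
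\end{proposition}

\begin{proof}
Put $\alpha=e^{\varphi}/6$. In Steps 1 and 2 we assume that $\varphi$ is smooth.

\medskip\noindent\textbf{Step 1.} We claim that the metric $g=e^{2\varphi}|dx|^2$ has injectivity radius greater than $\frac16$.

Its Gauss curvature is $K=-e^{-2\varphi}\Delta\varphi\leq e^2$. By Klingenberg's lemma \cite{Kl}, either the injectivity radius is at least $\pi/e$, or there is a closed geodesic whose length is twice the injectivity radius. Such a geodesic is simple, since no geodesic loop can be shorter. If it were contractible it would bound a disc $V$, and the Gauss--Bonnet formula would give
$$
2\pi=\int_VK\,dA_g=-\int_V\Delta\varphi\,dx\leq1 .
$$
So it is not contractible. Its Euclidean length is then at least $1$, and its $g$-length is at least $1/e$. In both cases the injectivity radius is at least $1/(2e)>\frac16$.

\medskip\noindent\textbf{Step 2.} For $\theta\in\R/2\pi\mathbb Z$, let $b(\theta)=(\cos\theta,\sin\theta)$. Consider the system
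\begin{equation}\label{shell}
\dot x=\alpha(x)b(\theta),\qquad\dot\theta=D\alpha(x)\cdot b'(\theta).
\end{equation}
Its divergence in $(x,\theta)$ is $D\alpha\cdot b+D\alpha\cdot b''=0$, so its flow preserves $dx\,d\theta$. Let $\eta$ be the law of the path $x(\cdot)$ when the initial condition is uniform, and let $\gamma$ be its endpoint law. Then $\eta\in\Pi(\gamma)$.

From \eqref{shell} we have $\ddot x=\alpha D\alpha$ and $|\dot x|=\alpha$. These paths are thus the zero energy motions in the potential $-\alpha^2/2$. By the Maupertuis--Jacobi principle, they are reparametrized geodesics of $\alpha^2|dx|^2=g/36$. Their $g$-speed is $e^{2\varphi}/6\leq\frac16$, so by Step 1 they minimize length on $[0,1]$.

Let $d$ be the distance induced by $\alpha^2|dx|^2$. For every path $\zeta$ of finite action,
\begin{equation}\label{calibration}
\int_0^1\Big(\tfrac12|\dot\zeta|^2+\tfrac12\alpha(\zeta)^2\Big)dt\geq\int_0^1\alpha(\zeta)|\dot\zeta|\,dt\geq d(\zeta(0),\zeta(1)),
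\end{equation}
and equality holds along the paths of $\eta$. In particular,
\begin{equation}\label{value}
\A(\eta)+\tfrac12\int\alpha^2dx=\int d\,d\gamma .
\end{equation}
Since $(x(t),\theta(t))$ is uniform at every time, we also have
\begin{equation}\label{stress}
\E_\eta\int_0^1\dot\omega\cdot\frac d{dt}\big[W(t,\omega)\big]dt=\int_0^1\int_{\T^2}\frac{\alpha^2}2\operatorname{div}W\,dx\,dt
\end{equation}
for every test field $W$.

\medskip\noindent\textbf{Step 3.} For general $\varphi$, its mollifications $\varphi_j$ satisfy the same hypotheses. Let $\alpha_j,\eta_j,\gamma_j,d_j$ be the objects constructed from them. Then $\alpha_j\to\alpha$ in $L^2$. The paths of $\eta_j$ are $\frac16$-Lipschitz, and so is $d_j$ in each variable. Along a subsequence, therefore, $\eta_j\to\eta$ and $\gamma_j\to\gamma$ narrowly, and $d_j$ converges uniformly. The limit $\eta$ belongs to $\Pi(\gamma)$ and is concentrated on $\frac16$-Lipschitz paths.

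For any $\nu\in\Pi(\gamma)$, integrating \eqref{calibration} and using \eqref{value} gives
$$
\A(\nu)\geq\int d_j\,d\gamma-\tfrac12\int\alpha_j^2dx=\A(\eta_j)+\int d_j\,d\gamma-\int d_j\,d\gamma_j .
$$
The difference of the last two integrals tends to zero. Hence
$$
\A(\nu)\geq\limsup_j\A(\eta_j)\geq\liminf_j\A(\eta_j)\geq\A(\eta).
$$
So $\eta$ is a solution, and the choice $\nu=\eta$ shows that $\A(\eta_j)\to\A(\eta)$. By Lemma \ref{lem:strong}, identity \eqref{stress} passes to the limit. Comparing it with \eqref{momentum}, we conclude that $Dp=-D(\alpha^2/2)$.
\end{proof}

\begin{theorem}\label{thm:example}
For every $n\geq2$ there are an endpoint law $\gamma$ and a solution to \eqref{KP}, with speeds at most $\frac16$, whose pressure is a time independent function $p\in L^\infty\cap H^1(\T^n)$ with the following properties. On every non-empty open subset of $\T^n$:
\begin{enumerate}
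\item $p$ does not agree almost everywhere with a continuous function, and in particular is not semi-concave;
\item $Dp$ does not belong to $L^q$ for any $q>2$;
\item $D^2p$ is not a measure.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $n=2$. Let $\Gamma$ be the Green function of $\T^2$, so that $\Delta\Gamma=\delta_0-1$, with the additive constant chosen so that $\Gamma\leq0$. It is integrable and tends to $-\infty$ at the origin. Choose a dense sequence $(y_i)_{i\geq1}$ in $\T^2$, and set
$$
\psi(x)=\sum_{i\geq1}2^{-i}\,\Gamma(x-y_i),\qquad\varphi=e^\psi-1 .
$$
Then $\psi\in L^1$, $\psi\leq0$ and $\Delta\psi\geq-1$. The mollifications $\psi_j$ of $\psi$ satisfy
$$
\Delta e^{\psi_j}=e^{\psi_j}\big(\Delta\psi_j+|D\psi_j|^2\big)\geq-1 ,
$$
and so $\Delta\varphi\geq-1$ in the limit. Proposition \ref{prop:flexible} therefore provides a solution with pressure $p=-\frac1{72}e^{2\varphi}$, up to a constant. This pressure is bounded, and it lies in $H^1$ by Theorem \ref{thm:pressure}.

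Since $\psi$ is finite almost everywhere, $\varphi>-1$ almost everywhere. On the other hand, $\psi\leq2^{-i}\Gamma(\cdot-y_i)$, so $\varphi(x)\to-1$ as $x\to y_i$ for every $i$. A continuous representative of $\varphi$ on an open set would thus equal $-1$ on a dense subset, and hence identically, which is a contradiction. This proves part 1.

In the plane, functions in $W^{1,q}$ with $q>2$ are continuous by Morrey's theorem, and functions whose Hessian is a measure are continuous by a theorem of Demengel \cite{De}. Parts 2 and 3 follow.

For $n\geq3$, take the product of this solution with the uniform measure on constant paths in $\T^{n-2}$. Any competitor projects to a competitor on $\T^2$ with no larger action, so the product is a solution. By \eqref{momentum}, its pressure is the same function of the first two coordinates. The three properties follow from the planar case by integrating over the remaining coordinates.
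\end{proof}

Theorem \ref{thm:example} disproves the semi-concavity conjecture. As the pressure is independent of time, it also rules out versions in which the semi-concavity constant is allowed to depend on $t$. Together with Theorem \ref{thm:pressure}, it shows that $2$ is exactly the best integrability exponent for $Dp$ among solutions of bounded speed when $n\geq2$.

\begin{remark}
Nor is there an a priori estimate for smooth endpoint maps. The pressure depends continuously on $\gamma$, from the narrow topology to the sense of distributions \cite{Ba}. For $n\geq2$, the endpoint laws induced by smooth volume preserving diffeomorphisms are narrowly dense \cite{BG}. A bound $D^2p\leq CI$ on a fixed open subset of $(0,1)\times\T^n$, uniform over these diffeomorphisms, would therefore pass to the pressure of Theorem \ref{thm:example}.
\end{remark}

Several questions remain. We do not know whether the weight in \eqref{weighted} can be removed without a bound on the speeds. The counterexample uses a general endpoint law, and we have not produced a single volume preserving map with discontinuous pressure. Our construction also says nothing about semi-concavity when $n=1$. Finally, the proofs of the positive results rely on translations, and we have not treated domains with boundary.

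\end{document}
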